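\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Gorenstein and Factorial Threefold Singularities]
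{Fundamental Groups of Gorenstein and Factorial Threefold Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A normal isolated complex singularity $X,0$ determines two groups: the fundamental group $G$ of its link and the divisor class group $A$ of its completed local ring. It is called factorial if $A=0$. By Brieskorn's theorem, the only nontrivial group $G$ arising from a factorial surface singularity is the binary icosahedral group. In dimension three, Kapovich and Koll\'ar realized every finitely presented group by a link, and Koll\'ar determined the groups arising from Cohen--Macaulay singularities.

We solve the corresponding problem for Gorenstein and for factorial threefold singularities. A pair $(G,A)$ arises from an isolated Gorenstein threefold singularity if and only if $G$ is finitely presented, $A$ is finitely generated, and the abelianization of $G$ is isomorphic to the torsion subgroup of $A$. Consequently, the groups arising from factorial isolated threefold singularities are exactly the finitely presented perfect groups.

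The proof uses logarithmic Chern classes to detect divisor classes on a resolution. Serre duality then supplies regluings of the formal neighborhood of the exceptional divisor which remove the unwanted classes and preserve the homotopy type of the link.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X,0$ be a normal isolated complex singularity with link $\Lk(X)$, and let $\Cl(X)$ denote the divisor class group of the complete local ring $\widehat{\cO}_{X,0}$. We say that $X$ is \emph{factorial} if $\Cl(X)=0$, that is, if $\widehat{\cO}_{X,0}$ has unique factorization. The relation between unique factorization and the topology of the link goes back to Mumford \cite{Mu}. Brieskorn \cite{Br} showed that $x^2+y^3+z^5=0$ is the only factorial surface germ which is singular. In this paper we determine the fundamental groups of the links of factorial singularities in dimension three.

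Koll\'ar \cite[Problem 2]{K1} asks which groups are fundamental groups of links, and proposes relating the answer to the algebraic properties of the singularity. Kapovich and Koll\'ar \cite{KK} proved that every finitely presented group occurs in dimension three. Answering a question of Wahl, Koll\'ar \cite[Thm.~4]{K1} proved that the groups of Cohen--Macaulay singularities are those with finite abelianization. These results leave open the Gorenstein case, and with it the factorial case, since a factorial threefold singularity is Gorenstein. One difficulty, pointed out in \cite[\S 2]{K1}, is that the conditions used to compute the fundamental group give up control of the canonical class. Singularities with Cartier canonical class and prescribed dual complex were later constructed in \cite[Thm.~4]{K2}, but that theorem makes no assertion about their depth, link or class group.

We will show that the Gorenstein condition imposes no further restriction, and that the rank of the class group may be prescribed as well. This gives a complete list of the pairs $(\pi_1(\Lk(X)),\Cl(X))$ for isolated Gorenstein threefold singularities (Theorem \ref{Thm6.1}). In particular, \emph{a finitely presented group is the fundamental group of the link of a factorial isolated threefold singularity if and only if it is perfect} (Corollary \ref{Cor6.2}). It matters here that we use the completion. The theorems of Parameswaran--Srinivas \cite{PS} and Brevik--Nollet \cite{BN} produce factorial algebraic local rings with a given completion, whereas we have to change the completion itself.

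We will do this by working with the formal neighborhood of the exceptional divisor in a resolution. For the \lq\lq formal models\rq\rq\ of \S\ref{S:2}, the class group is the kernel of a single homomorphism from a finitely generated group to $\C$. In \S\ref{S:3} we show that logarithmic Chern classes detect this group up to torsion. In \S\ref{S:4} we deduce that regluing the model changes the homomorphism into any other one. Then, in \S\ref{S:5}, we adapt the construction of \cite{K2} to obtain a formal model with given fundamental group. The classification follows in \S\ref{S:6}, and in \S\ref{S:7} we give examples and show that the answer is different in dimension four.

Several of the ideas have precedents. Obstructing a line bundle by a cup product with its Chern class is the basis of the infinitesimal Noether--Lefschetz theorem \cite{CGGH}. A duality between deformations and divisor classes of threefolds is used by Namikawa--Steenbrink \cite{NS}. For surfaces, Popescu-Pampu \cite{PP} produced Gorenstein structures on a fixed topological type by choosing the gluing of a resolution. The use of a sphere of degree one to remove a central meridian follows \cite[\S 6]{KK}.

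\vspace{2ex}
\centerline{CONTENTS}
\begin{enumerate}
\item Class Groups and Links of Isolated Singularities
\item Formal Models for Gorenstein Threefold Singularities
\item Detecting Divisor Classes using Logarithmic Chern Classes
\item Prescribing the Class Group by Regluing
\item Formal Models with Given Fundamental Group
\item Classification for Gorenstein and Factorial Singularities
\item Examples and Comparison with Other Dimensions
\end{enumerate}

\section{Class Groups and Links of Isolated Singularities}
\label{S:1}

\subsection*{Restrictions on the Class Group}

We begin by recalling three known results. Let $X,0$ be a normal isolated singularity, and let $U$ be the intersection of $X\setminus\{0\}$ with a small open ball, so that $U$ has the homotopy type of $\Lk(X)$.
\begin{itemize}
\item[a)] A normal complete Noetherian local $\C$-algebra with residue field $\C$ and an isolated singularity is the completed local ring of an algebraic variety \cite[Thm.~3.8]{Ar}. The class groups of the henselian, analytic and complete local rings of $X,0$ agree \cite{Ar}, \cite{El}.
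\item[b)] We have $H^p(U,\cO_U)=0$ for $0<p<\operatorname{depth}\cO_{X,0}-1$. If the depth is at least $3$, then $\Cl(X)$ is the group of holomorphic line bundles on $U$ (\cite{Si}; see \cite[\S 1]{K3}).
\item[c)] If $X$ is factorial and $\dim X\leq 4$, then $X$ is Cohen--Macaulay (Raynaud, Boutot, Hartshorne--Ogus; see \cite{HO}, \cite{Li}). It is then Gorenstein, because its canonical module is free.
\end{itemize}
These give the following well-known necessary conditions.

\begin{Proposition}
\label{Prop1.1}
Let $X,0$ be an isolated Cohen--Macaulay singularity of dimension at least $3$, and let $G=\pi_1(\Lk(X))$. Then $G$ is finitely presented, $G^{ab}$ is finite, and $\Cl(X)$ is finitely generated with torsion subgroup isomorphic to $G^{ab}$.
\end{Proposition}

\begin{proof}
The link is a closed manifold, so $G$ is finitely presented. A nowhere vanishing holomorphic function on $U$ extends to one on the contractible space $U\cup\{0\}$, and so has a logarithm. By b), the exponential sequence therefore gives $H^1(U;\Z)=0$ and an exact sequence
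\begin{equation}
\label{Eqn1.1}
0\longrightarrow \Cl(X)\longrightarrow H^2(\Lk(X);\Z)\longrightarrow H^2(U,\cO_U).
\end{equation}
Thus $G^{ab}$ is finite. The last term of \eqref{Eqn1.1} is torsion free. Hence $\Cl(X)$ has the same torsion subgroup as $H^2(\Lk(X);\Z)$, namely $\operatorname{Ext}(G^{ab},\Z)\simeq G^{ab}$.
\end{proof}

\subsection*{A Compact Model for the Link}

Let $Y\to X$ be a resolution, isomorphic over $X\setminus\{0\}$, whose reduced fiber over $0$ is a simple normal crossing (snc) divisor $E=\sum E_i$. We let $N_i=\cO_Y(E_i)|_E$, with canonical section $s_i$, and we let $S(N_i)$ denote the circle bundle of closed real rays in $N_i$. Following A'Campo \cite{AC} and Kato--Nakayama \cite{KN}, we form
\begin{equation}
\label{Eqn1.2}
M \,=\, \{(p,(u_i)) : p\in E,\ u_i\in S(N_i)_p,\ s_i(p)\in u_i \text{ for all } i\}.
\end{equation}
This space depends only on $E$ and the pairs $(N_i,s_i)$.

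The same formula over $Y$ defines the real oriented blow-up of $Y$ along $E$. It is a topological manifold with interior $Y\setminus E$ and boundary $M$. The collars of $M$ and the small balls about $0$ give two cofinal systems of punctured neighborhoods of $0$, so $M$ is homotopy equivalent to $\Lk(X)$. For a small representative $X$, the manifold $Y$ deformation retracts onto $E$. Hence $\pi_1(M)\to\pi_1(E)$ is surjective, and its kernel is normally generated by the meridians of the $E_i$.

\section{Formal Models for Gorenstein Threefold Singularities}
\label{S:2}

Let $\fY$ be a formal scheme over $\C$ which is Zariski locally the completion of a smooth threefold along an snc divisor. We suppose that its reduced scheme $E=\sum E_i$ is connected and projective. We denote the ideal of $E$ by $I$, and set
$$ E^{(k)}=(E,\cO_{\fY}/I^k), \qquad L=I/I^2, $$
so that $I^k/I^{k+1}=L^k$. The pairs $(N_i,s_i)$ and the space $M$ are defined as before.

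\begin{Definition}
\label{Def2.1}
We call $\fY$ a \emph{formal model of level $m$}, where $m\geq1$, if:
\begin{itemize}
\item[i)] $\cO(-B)|_E$ is ample for some $B=\sum b_iE_i$ with all $b_i>0$;
\item[ii)] some positive power of $L$ is globally generated, and each $L|_{E_i}$ is big;
\item[iii)] $H^1(E,L^k)=0$ for all $k\geq 0$; and
\item[iv)] $\omega_E\simeq L^m$.
\end{itemize}
\end{Definition}

These conditions involve only $E$ and the $N_i$. As $E$ is reduced, connected and Gorenstein, Serre duality gives
\begin{equation}
\label{Eqn2.1}
H^1(E,L^k)=0 \ \ (k\in\Z),\qquad H^2(E,L^m)\simeq\C,\qquad H^2(E,L^k)=0\ \ (k>m).
\end{equation}

\subsection*{The Singularity Defined by a Formal Model}

The next result is a standard type of contraction criterion, and we include the proof.

\begin{Proposition}
\label{Prop2.2}
A formal model $\fY$ is the completion along $E$ of a resolution $Y\to X$, as in \S\ref{S:1}, of a normal isolated threefold singularity $X,0$.
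\end{Proposition}

\begin{proof}
We filter $R=H^0(\fY,\cO_\fY)$ by $R_k=H^0(\fY,I^k)$. It is complete for this filtration. By iii), its associated graded ring is $\bigoplus_{k\geq0}H^0(E,L^k)$, which is finitely generated by ii) and equals $\C$ in degree $0$. Hence $R$ is a complete Noetherian local ring with maximal ideal $\fm=R_1$, and the filtration defines the $\fm$-adic topology.

If $L^k$ is globally generated with $k>0$, then $R_k$ generates $I^k$, and so $I^k\subset\fm\cO_\fY\subset I$. Thus $\fY$ is adic and proper over $\operatorname{Spf}R$. By i) and Grothendieck's algebraization theorem \cite[Thm.~5.4.5]{Gr}, it is the completion of a projective $R$-scheme $\cY$ on which $\cO(-B)$ is ample. The closed points of $\cY$ lie on $E$, so $\cY$ is regular, connected and of dimension $3$. As $H^0(\cY,\cO)=R$, the ring $R$ is a normal domain.

On $\cY\setminus E$ the ample bundle $\cO(-B)$ is trivial. Hence $\cY\setminus E\to\Spec R\setminus\{\fm\}$ is finite, and it is an isomorphism because $H^0(\cY,\cO)=R$. By a) of \S\ref{S:1}, we have $R=\widehat{\cO}_{X,0}$ for an algebraic $X$. Lastly, for large $j$ the scheme $\cY$ is the blow-up of the $\fm$-primary ideal $H^0(\cY,\cO(-jB))$. This ideal comes from $X$, and we let $Y$ be its blow-up on $X$.
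\end{proof}

\subsection*{The Class Group as the Kernel of an Obstruction}

For $k\geq1$, the sequence $0\to L^k\to\cO^*_{E^{(k+1)}}\to\cO^*_{E^{(k)}}\to1$ and condition iii) give an exact sequence
\begin{equation}
\label{Eqn2.2}
0\longrightarrow\Pic(E^{(k+1)})\longrightarrow\Pic(E^{(k)})\longrightarrow H^2(E,L^k).
\end{equation}
The bundles $\cO(E_i)$ are defined on all of $\fY$. Hence, for $k=m$ the last map induces a homomorphism
$$ o:\Gamma\longrightarrow H^2(E,L^m)\simeq\C, \qquad\text{where}\quad \Gamma=\Pic(E^{(m)})/\langle\cO(E_i)\rangle . $$
By \eqref{Eqn2.2}, $\Gamma$ is a subgroup of $\Pic(E)/\langle N_i\rangle$. It is finitely generated, since $H^1(E,\cO_E)=0$ implies $\Pic(E)\subset H^2(E;\Z)$.

\begin{Proposition}
\label{Prop2.3}
The singularity $X,0$ defined by a formal model is Gorenstein, and $\Cl(X)\simeq\ker(o)$.
\end{Proposition}

\begin{proof}
We keep the notation of the preceding proof. The maps $H^0(\cO_{E^{(k+1)}})\to H^0(\cO_{E^{(k)}})$ are surjective by iii). Together with Grothendieck's existence theorem, this gives
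$$ \Pic(\cY)=\Pic(\fY)=\varprojlim\Pic(E^{(k)}). $$
By \eqref{Eqn2.1} and \eqref{Eqn2.2}, this group equals $\Pic(E^{(m+1)})$ and injects into $\Pic(E)$. Since $\cY$ is regular,
$$ \Cl(X)=\Pic(\cY\setminus E)=\Pic(\cY)/\langle\cO(E_i)\rangle=\ker(o). $$

Next, $\omega_Y((m+1)E)$ restricts on $E$ to $\omega_E\otimes L^{-m}$, which is trivial. It is therefore trivial on $\cY$, and the canonical module of $R$ is free. By \eqref{Eqn2.1} and the theorem on formal functions, $H^1(\cY,\cO(jE))=0$ for all $j$. Thus
$$ H^2_\fm(R)=H^1(\cY\setminus E,\cO)=\varinjlim_j H^1(\cY,\cO(jE))=0. $$
As $R$ is normal of dimension $3$, it is Cohen--Macaulay, and hence Gorenstein.
\end{proof}

\section{Detecting Divisor Classes using Logarithmic Chern Classes}
\label{S:3}

Let $\fY$ be a formal model of level $m$. We let $\Omega=\Omega^1_\fY(\log E)$ be the locally free sheaf of continuous logarithmic $1$-forms. Its dual $\cT$ is the sheaf of continuous derivations which preserve the ideal of each $E_i$.

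Since $dI\subset I\Omega$, a local unit $u$ of $\cO_E$ has a well-defined logarithmic derivative $d\log u$ in $\Omega|_E$. Applying this to transition functions gives the \emph{logarithmic Chern class}
$$ c:\Pic(E)\otimes\C\longrightarrow H^1(E,\Omega|_E). $$

\begin{Lemma}
\label{Lem3.1}
The kernel of $c$ is spanned by the $N_i$. Hence $c$ induces an injection $\Gamma\otimes\C\to H^1(E,\Omega|_E)$.
\end{Lemma}

\begin{proof}
We use a sufficiently fine affine cover $\{U_\alpha\}$, with local equations $x_{i,\alpha}$ for the $E_i$. The forms $d\log x_{i,\alpha}$ are sections of $\Omega$, so $c(N_i)=0$.

Conversely, let $D=\sum\lambda_jD_j$ satisfy $c(D)=0$. If $u^j_{\alpha\beta}$ are transition functions for $D_j$, then
$$ \sum_j\lambda_j\,d\log u^j_{\alpha\beta}=\eta_\beta-\eta_\alpha $$
for sections $\eta_\alpha$ of $\Omega|_E$. The left side has no residues. Hence the residues of the $\eta_\alpha$ along $E_i$ patch to a function on $E_i$, which is a constant $a_i$. We subtract $\sum a_i\,d\log x_{i,\alpha}$ from $\eta_\alpha$, and alter $D$ by the corresponding combination of the $N_i$. We may thus assume that all of the residues vanish.

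Then $\eta_\alpha$ lifts to a $1$-form without poles, which is unique modulo $I\Omega$. The forms in $I\Omega$ have no poles and pull back to zero on every $E_i$. So the $\eta_\alpha$ have well-defined pull-backs to $E_i$, and these show that $c_1(D|_{E_i})=0$ in $H^1(E_i,\Omega^1_{E_i})$. Therefore $D$ has degree $0$ on every curve in $E$.

On a projective scheme, a numerically trivial line bundle has a positive power in $\Pic^0$ \cite[Thm.~9.6.3]{Kl}, and here $\Pic^0(E)=0$. Thus the degrees on curves separate the elements of $\Pic(E)\otimes\Q$, and hence those of $\Pic(E)\otimes\C$. It follows that $D=0$.
\end{proof}

We shall also need the following vanishing result.

\begin{Lemma}
\label{Lem3.2}
For $k>m$, we have $H^2(E,\cT|_E\otimes L^k)=0$.
\end{Lemma}

\begin{proof}
The dual space is $H^0(E,\Omega|_E\otimes L^{-j})$, where $j=k-m>0$. As $E$ is reduced, it suffices to show that $\Omega|_{E_i}\otimes L^{-j}$ has no nonzero section. Let $\Delta_i$ be the snc divisor cut on $E_i$ by the other components. We have the residue sequence
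$$ 0\longrightarrow\Omega^1_{E_i}(\log\Delta_i)\longrightarrow\Omega|_{E_i}\longrightarrow\cO_{E_i}\longrightarrow0. $$
Since $L|_{E_i}$ is big, $H^0(E_i,L^{-j})=0$. By the Bogomolov--Sommese theorem \cite[Cor.~6.9]{EV}, an invertible subsheaf of $\Omega^1_{E_i}(\log\Delta_i)$ has Iitaka dimension at most $1$. So there is no nonzero map $L^j|_{E_i}\to\Omega^1_{E_i}(\log\Delta_i)$ either.
\end{proof}

\section{Prescribing the Class Group by Regluing}
\label{S:4}

We now combine the two lemmas to obtain a local Noether--Lefschetz theorem.

\begin{Thm}
\label{Thm4.1}
Let $X,0$ be defined by a formal model $\fY$ of level $m$, and let $\Lambda\subset\Gamma$ be a subgroup with $\Gamma/\Lambda$ torsion free. Then there is an isolated Gorenstein threefold singularity $X',0$ such that:
\begin{itemize}
\item[a)] $X'$ has a resolution with the same exceptional divisor $E$ and the same pairs $(N_i,s_i)$, so that $\Lk(X')$ is homotopy equivalent to $\Lk(X)$; and
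\item[b)] $\Cl(X')\simeq\Lambda$.
\end{itemize}
\end{Thm}

\begin{proof}
We first associate a new formal model to any class $\xi\in H^1(E,\cT|_E\otimes L^m)$.

For $k\geq1$, a section of $I^k\cT$ sends $I^j$ into $I^{j+k}$, so its exponential is an automorphism of $\cO_\fY$. Also $[I^k\cT,I^l\cT]\subset I^{k+l}\cT$. By the Baker--Campbell--Hausdorff formula, $\cG_k=\exp(I^k\cT)$ is a sheaf of groups, and for $k\geq m$ the subgroup
$$ \cG_k/\cG_{k+1}\,\simeq\,\cT|_E\otimes L^k $$
is central in $\cG_m/\cG_{k+1}$. We represent $\xi$ by a \v Cech cocycle $(\xi_{\alpha\beta})$ on a finite affine cover, and choose lifts $g_{\alpha\beta}\in\cG_m(U_{\alpha\beta})$.

Suppose that $g_{\alpha\beta}g_{\beta\gamma}g_{\alpha\gamma}^{-1}\in\cG_k$ for some $k>m$; initially this holds for $k=m+1$. Modulo $\cG_{k+1}$, these elements form a $2$-cocycle with values in $\cT|_E\otimes L^k$, which is a coboundary by Lemma \ref{Lem3.2}. Hence we may multiply the $g_{\alpha\beta}$ by sections of $\cG_k$ so that the products lie in $\cG_{k+1}$. In the limit we obtain lifts satisfying $g_{\alpha\beta}g_{\beta\gamma}=g_{\alpha\gamma}$.

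We let $\fY_\xi$ be the formal scheme obtained by regluing the $\fY|_{U_\alpha}$. Its functions are the collections $(f_\alpha)$ with $f_\alpha=g_{\alpha\beta}(f_\beta)$. Each $g_{\alpha\beta}$ is the identity modulo $I^m$, and it multiplies a local equation of $E_i$ by a unit in $1+I^m$. Therefore the regluing does not change $E^{(m)}$, nor the bundles $\cO(E_i)|_{E^{(m)}}$ with their canonical sections. Hence $\fY_\xi$ is a formal model of level $m$ with the same data $(E,N_i,s_i)$ and the same group $\Gamma$.

Second, we compute its obstruction homomorphism $o_\xi$. Let $D\in\Pic(E^{(m)})$. After refining the cover, we lift transition functions of $D$ to units $u_{\alpha\beta}$ modulo $I^{m+1}$. Then
$$ u_{\alpha\beta}\,u_{\beta\gamma}\,u_{\alpha\gamma}^{-1}=1+o_{\alpha\beta\gamma}, $$
where $(o_{\alpha\beta\gamma})$ represents $o(D)$. On $\fY_\xi$ we regard $u_{\alpha\beta}$ as a function written in the chart $\alpha$. In that chart the corresponding product, modulo $I^{m+1}$, is
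$$ u_{\alpha\beta}\;g_{\alpha\beta}(u_{\beta\gamma})\;u_{\alpha\gamma}^{-1}
=1+o_{\alpha\beta\gamma}+\langle\xi_{\alpha\beta},\,d\log u_{\beta\gamma}\rangle . $$
Thus
\begin{equation}
\label{Eqn4.1}
o_\xi(D)=o(D)+\xi\cup c(D)\qquad\text{in } H^2(E,L^m).
\end{equation}

Lastly, as $L^m\simeq\omega_E$, the cup product in \eqref{Eqn4.1} is the perfect pairing of Serre duality,
$$ H^1(E,\cT|_E\otimes\omega_E)\times H^1(E,\Omega|_E)\longrightarrow H^2(E,\omega_E)\simeq\C. $$
By Lemma \ref{Lem3.1}, every homomorphism $\Gamma\to\C$ therefore equals $o_\xi$ for some $\xi$. The group $\Gamma/\Lambda$ is free of finite rank, so it embeds in $\C$, and we may choose $\xi$ with $\ker(o_\xi)=\Lambda$. By Propositions \ref{Prop2.2} and \ref{Prop2.3}, the singularity $X'$ defined by $\fY_\xi$ is Gorenstein with class group $\Lambda$. Both links have the homotopy type of the space \eqref{Eqn1.2}.
\end{proof}

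\section{Formal Models with Given Fundamental Group}
\label{S:5}

Throughout this section, $G$ is a finitely presented group with $G^{ab}$ finite, and $r\geq0$ is an integer. We construct a formal model of level $1$ with $\pi_1(M)\simeq G$ and $\operatorname{rank}\Gamma\geq r$.

\subsection*{A Canonically Polarized Normal Crossing Surface}

We choose a finite connected $3$-dimensional simplicial complex $\mathcal C$ with $\pi_1(\mathcal C)\simeq G$. By Koll\'ar \cite[Thm.~1]{K2}, there is a smooth projective fourfold $P$ with an snc divisor $W=W_1+\dots+W_\nu$ whose dual complex is $\mathcal C$ and whose strata are all rational. As $\mathcal C$ is simplicial, each nonempty intersection of components of $W$ is irreducible.

We blow up $q=r+\nu+1$ points of $W_1$ which lie on no other component, and replace $W$ by its strict transform. This preserves the properties just stated, and we keep the notation $P$ and $W$. Let $P_1,\dots,P_q$ be the exceptional divisors, and let $e_j$ be a line in the plane $P_j\cap W_1$. Subtracting $\sum P_j$ from the pull-back of a sufficiently ample divisor gives an ample divisor $\Theta$ with $\Theta\cdot e_j=1$ for all $j$. We set $\cL=a\Theta+P_1$, so that
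\begin{equation}
\label{Eqn5.1}
\cL\cdot(e_2-e_1)=1 .
\end{equation}
We take $a$ so large that $\cL$, $\cL-K_P-W$ and $\cL+W$ are very ample. We then choose general members
$$ V\in|\cL-K_P-W|,\qquad H\in|\cL+W|, $$
so that $W+V+H$ is snc. Let $Z=W\cap V$, with components $Z_i=W_i\cap V$. We also write $\cL$ for the associated line bundle.

\begin{Lemma}
\label{Lem5.1}
We have $\omega_Z\simeq\cL|_Z$, and $H^1(Z,\cL^k)=0$ for all $k\in\Z$.
\end{Lemma}

\begin{proof}
The first statement is the adjunction formula. For the second, a projective snc variety $S=\bigcup S_i$ has the resolution
$$ 0\to\cO_S\to\bigoplus_i\cO_{S_i}\to\bigoplus_{i<j}\cO_{S_i\cap S_j}\to\cdots . $$
By Kodaira vanishing on the strata, $H^p(S,\mathcal A^{-1})=0$ for $\mathcal A$ ample and $p<\dim S$. Taking $S=Z$ proves the claim for $k<0$. For $S=W$ the strata are rational, so the resolution also gives $H^1(W,\cO_W)=H^1(\mathcal C;\C)=0$. Since $H^2(W,\cO_W(-V))=0$, the claim follows for $k=0$. Serre duality exchanges $k$ and $1-k$, which gives the remaining cases.
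\end{proof}

\subsection*{Constructing the Formal Model}

We next apply the blow-up and small resolution of \cite[\S 3]{K2}. The class of $H$ was chosen so that the new normal bundle of $Z$ will be exactly $\omega_Z^{-1}$.

Let $w$ and $h$ be the sections defining $Z$ and $H\cap V$ in $V$. Let $V_1$ be the hypersurface $w=th$ in the total space of $\cL^{-1}|_V$, where $t$ is the tautological section. The divisor $t=0$ in $V_1$ is a copy of $Z$ with normal bundle $\cL^{-1}|_Z$. Along this divisor $V_1$ is smooth, except at the points of $H\cap Z_i\cap Z_j$, where it has a node
$$ xy=th,\qquad Z_i=\{x=t=0\},\quad Z_j=\{y=t=0\}. $$
No node is a triple point of $Z$. As $H$ is ample, every double curve $Z_i\cap Z_j$ contains a node.

We blow up $Z_1$, then the strict transform of $Z_2$, and so on. In a neighborhood of $Z$ this gives a small resolution $\rho:V_2\to V_1$. At a node with $i<j$ it is the blow-up of the ideal $(x,t)$. In the chart $t=xt'$ the coordinates are $(x,t',h)$, and in the chart $x=tx'$ they are $(t,x',y)$. Hence $E=\rho^*Z$ is a reduced snc divisor. Its components $E_i$ are blow-ups of the $Z_i$ at points, and $E_i\cap E_j\simeq Z_i\cap Z_j$. The exceptional curve $\ell$ over the node lies in $E_i$, meets $E_j$ transversely at one point, and meets no other component. As $E\cdot\ell=0$, we have $E_j\cdot\ell=1$ and $E_i\cdot\ell=-1$.

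\begin{Proposition}
\label{Prop5.2}
The completion $\fY$ of $V_2$ along $E$ is a formal model of level $1$, and $\operatorname{rank}\Gamma\geq r$.
\end{Proposition}

\begin{proof}
The surface $E$ is projective, and it is connected because $\mathcal C$ is. We have $L=\rho^*(\cL|_Z)$, which gives ii) of Definition \ref{Def2.1}. The divisor $\sum_k kE_k$ has degree $j-i>0$ on each curve $\ell$ as above, so it is $\rho$-ample. Thus i) holds for $B=bE-\sum_k kE_k$ with $b$ large.

Nodes are rational singularities and $E=\rho^*Z$, so $R\rho_*\cO_E=\cO_Z$. Then iii) follows from Lemma \ref{Lem5.1}. A small resolution is crepant, so $\omega_E=\rho^*\omega_Z=L$, which is iv).

By the Lefschetz hyperplane theorem, the maps
$$ H^2(W_1;\Z)\longrightarrow H^2(Z_1;\Z)\longrightarrow H^2(E_1;\Z) $$
are injective. Hence the pull-backs of the $\cO(P_j)$ are linearly independent in $\Pic(E)$, and $\Gamma=\Pic(E)/\langle N_i\rangle$ has rank at least $q-\nu\geq r$.
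\end{proof}

\subsection*{The Fundamental Group of the Link}

\begin{Proposition}
\label{Prop5.3}
For this formal model, $\pi_1(M)\simeq G$.
\end{Proposition}

\begin{proof}
The $W_i$ are smooth projective rational threefolds. By the Lefschetz theorem, each $E_i$ is simply connected and each nonempty $E_i\cap E_j$ is connected. For a cover by subcomplexes with these properties, the union and the nerve have the same fundamental group \cite[Thm.~6]{Bj}. The nerve is the $2$-skeleton of $\mathcal C$, because $V$ meets exactly those strata of $W$ which have positive dimension. Hence $\pi_1(E)\simeq G$. By \S\ref{S:1}, it remains to show that the meridians are trivial in $\pi_1(M)$.

First, we show that they all define one central element. Let $M_i\subset M$ be the preimage of $E_i$. The circle acts on $M_i$ by rotating $u_i$, and the orbit of $z\in M_i$ is a meridian $\gamma_i(z)\in\pi_1(M,z)$. Transport along a path in $M_i$ from $z$ to $z'$ sends $\gamma_i(z)$ to $\gamma_i(z')$.

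We claim that $\gamma_i(z)=\gamma_j(z)$ for $z\in M_i\cap M_j$, where $i<j$. This set is path connected, so we may take $z$ over the point $\ell\cap E_j$, where $\ell$ is the exceptional curve of a node on $Z_i\cap Z_j$. The preimage $T$ of $\ell$ in $M$ is a circle bundle, with fiber $\gamma_i$, over the real oriented blow-up of $\ell$ at one point. The base is a closed disk, so $\pi_1(T)$ is infinite cyclic and generated by $\gamma_i$. Near $\ell$ the function $t$ is an equation for $E$. Thus $\arg t$ defines a map $T\to S^1$ which has degree $1$ on both $\gamma_i$ and $\gamma_j$. This proves the claim.

We have therefore obtained an element $\gamma(z)\in\pi_1(M,z)$ for every $z\in M$. The $M_i$ are subcomplexes of a triangulation of $M$, so each path is homotopic to a concatenation of paths lying in the various $M_i$. Hence $\gamma$ is invariant under transport along all paths. It is then central, and every positively oriented meridian equals $\gamma$.

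Second, we show that $\gamma=1$. The maps $H_2(E_1;\Z)\to H_2(Z_1;\Z)\to H_2(W_1;\Z)$ are surjective, and $E_1$ is simply connected. So there is a map $\sigma:S^2\to E_1$ whose class is sent to $e_1-e_2$. Let $Y$ be the resolution from Proposition \ref{Prop2.2}, over a small representative $X$. By \eqref{Eqn5.1}, the intersection number of $\sigma$ with $E$ in $Y$ is $1$. We perturb $\sigma$ in $Y$ so that it misses the double curves and is transverse to $E$. Removing small disks about the intersection points gives a relation in $\pi_1(Y\setminus E)\simeq\pi_1(M)$. It says that a product of conjugates of $\gamma^{\pm1}$, with exponent sum $1$, is trivial. Since $\gamma$ is central, $\gamma=1$.
\end{proof}

\section{Classification for Gorenstein and Factorial Singularities}
\label{S:6}

We can now show that the conditions of Proposition \ref{Prop1.1} are the only ones.

\begin{Thm}
\label{Thm6.1}
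For a group $G$ and an abelian group $A$, the following are equivalent.
\begin{itemize}
\item[a)] There is an isolated Gorenstein threefold singularity $X,0$ with $\pi_1(\Lk(X))\simeq G$ and $\Cl(X)\simeq A$.
\item[b)] The group $G$ is finitely presented, $G^{ab}$ is finite, and $A\simeq\Z^r\oplus G^{ab}$ for some $r\geq0$.
\end{itemize}
\end{Thm}

\begin{proof}
By Proposition \ref{Prop1.1}, a) implies b). Conversely, given b), Propositions \ref{Prop5.2} and \ref{Prop5.3} provide a formal model with $\pi_1(M)\simeq G$ and $\operatorname{rank}\Gamma\geq r$. We choose $\Lambda\subset\Gamma$ of rank $r$ with $\Gamma/\Lambda$ torsion free. Theorem \ref{Thm4.1} gives an isolated Gorenstein threefold singularity whose link has fundamental group $G$ and whose class group has rank $r$. By Proposition \ref{Prop1.1}, the torsion subgroup of this class group is isomorphic to $G^{ab}$.
\end{proof}

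\begin{Corollary}
\label{Cor6.2}
A group is the fundamental group of the link of a factorial isolated threefold singularity if and only if it is finitely presented and perfect.
\end{Corollary}

\begin{proof}
Such a singularity is Gorenstein by c) of \S\ref{S:1}, so this is the case $A=0$ of Theorem \ref{Thm6.1}.
\end{proof}

We collect the answers for the four classes of singularities in Table \ref{Table1}.

\begin{table}[h]
\begin{tabular}{|l|l|l|}
\hline
Isolated threefold singularity & Condition on $G$ & Reference\\
\hline
normal & none & \cite{KK}\\
\hline
Cohen--Macaulay & $G^{ab}$ finite & \cite{K1}\\
\hline
Gorenstein, class group of given rank & $G^{ab}$ finite & Theorem \ref{Thm6.1}\\
\hline
factorial & $G^{ab}=0$ & Corollary \ref{Cor6.2}\\
\hline
\end{tabular}
\vspace{1ex}
\caption{Necessary and sufficient conditions for a finitely presented group $G$ to be the fundamental group of a link of the given type.}
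\label{Table1}
\end{table}

\section{Examples and Comparison with Other Dimensions}
\label{S:7}

The first example shows that regluing removes classes which survive every deformation of the exceptional divisor.

\begin{Example}
\label{Ex7.1}
Let $E$ be a smooth simply connected surface with $K_E$ ample, $K_E^2=1$ and $p_g=0$. Such surfaces are obtained by deforming the Barlow surface \cite{CL}. The completion of the total space of $\omega_E^{-1}$ along its zero section is a formal model of level $1$, and it defines the canonical cone $X$ over $E$. Here $o=0$ and $\Pic(E)=H^2(E;\Z)\simeq\Z^9$, so
$$ \Cl(X)=\Gamma=H^2(E;\Z)/\Z K_E\simeq\Z^8. $$
The same holds for every canonically polarized deformation of $E$. Nevertheless, for each $0\leq r\leq8$, Theorem \ref{Thm4.1} gives a Gorenstein singularity with the same exceptional surface and normal bundle whose class group is $\Z^r$. This cannot happen for rational singularities, for which $\Cl(X)=H^2(\Lk(X);\Z)$ by Flenner \cite{Fl}.
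\end{Example}

\begin{Example}
\label{Ex7.2}
Higman's group is finitely presented, infinite and perfect, and it has no nontrivial finite quotient. By Corollary \ref{Cor6.2}, there is a factorial isolated threefold singularity whose link has infinite fundamental group but no nontrivial connected finite covering.
\end{Example}

Lastly, Corollary \ref{Cor6.2} fails in dimension four as well as in dimension two.

\begin{Proposition}
\label{Prop7.3}
If $X,0$ is a factorial isolated singularity of dimension $4$ and $G=\pi_1(\Lk(X))$, then $H_2(G;\Q)=0$.
\end{Proposition}

\begin{proof}
By c) of \S\ref{S:1}, $X$ is Cohen--Macaulay, so $H^2(U,\cO_U)=0$ by b). Then \eqref{Eqn1.1} gives $H^2(\Lk(X);\Z)=\Cl(X)=0$. By Hopf's theorem, $H_2(G;\Q)$ is a quotient of $H_2(\Lk(X);\Q)$, and so it vanishes.
\end{proof}

For instance, the triangle group $\langle a,b\mid a^2,\,b^3,\,(ab)^7\rangle$ is perfect and has second Betti number $1$. It therefore arises from a factorial isolated singularity of dimension three, but from none of dimension two or four.

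\begin{Remark}
\label{Rem7.4}
The proof of Theorem \ref{Thm4.1} uses that the obstructions to extending line bundles lie in the top degree cohomology of $E$, which is special to threefolds. We do not determine the groups of factorial isolated singularities in any dimension greater than three. It also remains to decide whether every nonrational isolated Gorenstein threefold singularity has the same link as one with finite class group. Theorem \ref{Thm4.1} proves this, up to homotopy equivalence, for the singularities defined by formal models.
\end{Remark}

\end{document}
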